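# Classification and Stability of Corners in the Obstacle Problem for the Complex Monge–Ampère Operator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the boundary of the contact set of a plurisubharmonic envelope on a compact Kähler manifold. At a nondegenerate point of positive density we show that the blowup limit is unique, and that it is twice the squared distance to a convex cone whose normals span an isotropic subspace. Every such cone occurs. We then show that corners cannot in general be removed by perturbation: on every compact Kähler manifold of dimension at least two there is an open set of smooth obstacles whose free boundaries all have a corner. Thus the analogue of Schaeffer's generic regularity conjecture is false in several complex variables.

## 1 Introduction

Let $(X,\omega)$ be a compact Kähler manifold of complex dimension $n$, and let $F\in C^\infty(X)$. We consider the envelope
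$$P(F):=\sup\{v : v\text{ is }\omega\text{-plurisubharmonic},\ v\le F\}.$$
With $\theta:=\omega+i\partial\bar\partial F$, the function $w:=F-P(F)\ge0$ solves the obstacle problem
$$(\theta-i\partial\bar\partial w)^n=\chi_{\{w=0\}}\,\theta^n . \tag{1.1}$$
The right hand side is the equilibrium measure of pluripotential theory. We are interested in the shape of the contact set $\Lambda:=\{w=0\}$ near a *nondegenerate* free boundary point, by which we mean a point of $\partial\Lambda$ where $\theta>0$.

When $n=1$ this is the classical obstacle problem. By the work of Caffarelli [C1, C2] the boundary is smooth wherever $\Lambda$ has positive density, so there are no corners. (See also Sakai [Sa].) Schaeffer [Sc] conjectured that classical free boundaries are generically smooth everywhere. This was proved by Monneau [Mon] in the plane and by Figalli, Ros-Oton, and Serra [FRS] up to real dimension four, and the recent preprints [K, Hu] treat dimensions five and six.

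When $n>1$ the equation is degenerate and much less is known. The set $\Lambda$ governs the asymptotics of Bergman kernels and of the associated point processes. In that connection Berman has pointed out the difficulty of the boundary regularity problem and the near absence of general results (see the introductions of [B2, B3]). Ross and Witt Nyström [RW] proved smoothness of the boundary for envelopes with a small prescribed pole along a submanifold, and smoothness is a hypothesis in Molag's conjectures on edge universality [Mol]. On the other hand, products and toric examples have corners (compare [SZ, B1]). These examples are very symmetric, and they leave two questions open. Which corners are possible? Do they disappear for a generic $F$, as the analogue of Schaeffer's conjecture would predict? We answer both.

Write $z\cdot e:=\operatorname{Re}\sum z_j\bar e_j$. We call a closed convex cone $K\subsetneq\mathbb C^n$ *admissible* if it has nonempty interior and its polar cone $N:=\{\nu:\nu\cdot z\le0\text{ for all }z\in K\}$ is isotropic:
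$$i\mu\cdot\nu=0\qquad\text{for all }\mu,\nu\in N. \tag{1.2}$$
Equivalently, after a unitary change of coordinates, $K=K'+i\mathbb R^n$ with $K'\subset\mathbb R^n$. Our first result combines Theorems 5.1 and 5.2.

**1.1 Theorem (Classification of Blowup Limits).** *Suppose that $\Lambda$ has positive upper density at a nondegenerate free boundary point. Take holomorphic coordinates centered there in which $\theta(0)=i\partial\bar\partial|z|^2$. Then there is an admissible cone $K$ such that $r^{-1}\Lambda\to K$ as $r\downarrow0$, and*
$$w(z)=2\operatorname{dist}(z,K)^2+o(|z|^2).$$
*Conversely, on every $(X,\omega)$, each admissible cone arises in this way from some smooth $F$.*

We call the point a *corner* if $K$ is not a half-space. When $n=1$, Equation (1.2) excludes corners. In general it is a closed condition on the normals at a corner, so one might expect a small perturbation to destroy it. Our second result (see Theorem 6.3) shows that this need not happen.

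**1.2 Theorem (Failure of Generic Regularity).** *Let $(X,\omega)$ be any compact Kähler manifold with $n\ge2$. There is a nonempty set $\mathcal U\subset C^\infty(X)$, open in the $C^{12}$ topology, such that for every $F\in\mathcal U$ the contact set has a nondegenerate corner. The cone at this corner is the intersection of two half-spaces, and $\mathcal U$ can be chosen so that its opening angle is as close to $\pi/2$ as we like.*

In particular, for $F\in\mathcal U$ the support of the equilibrium measure does not have $C^1$ boundary. A related stable irregularity was found by Darvas [Da], who produced open sets of pairs of Kähler potentials which cannot be joined by smooth geodesics. We do not treat points where $\theta$ degenerates, and we make no uniqueness claim at points of density zero.

The paper is organized as follows. Section 2 fixes notation and states the results that we quote. Section 3 contains a maximum principle and the convergence in measure of rescaled contact sets. In Section 4 we study global solutions. There is no Harnack inequality, and we replace it with a barrier built from Hörmander's estimate. We then obtain Equation (1.2) from a Phragmén–Lindelöf argument. Section 5 proves Theorem 1.1. In Section 6 we construct the stable corner from two holomorphic discs whose boundaries cross. Two elementary lemmas are left to the Appendix.

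## 2 Notation and Background Results

We abbreviate plurisubharmonic to psh. We write $\mathbb D$ for the unit disc, $B_r(x)$ for balls, $\partial_j:=\partial/\partial z_j$, and $u_{j\bar k}:=\partial_j\bar\partial_ku$. For $e\in\mathbb C^n$, $w_e$ is the real directional derivative, and $D^2w$ is the real Hessian.

**2.1 Theorem (Optimal Regularity; Tosatti [T], Chu and Zhou [CZ]).** *$P(F)\in C^{1,1}(X)$, and Equation (1.1) holds.*

For integral classes this is due to Berman [B1]. If $\varphi$ is a local potential for $\omega$, then near a nondegenerate point the functions $\phi:=\varphi+F$ and $u:=\varphi+P(F)$ fit the following definition.

**2.2 Definition (Solutions).** Let $\phi$ be smooth and strictly psh on an open set $U\subset\mathbb C^n$. A *solution* is a psh function $u\le\phi$ with Lipschitz gradient such that $\det(u_{j\bar k})=0$ a.e. in $\Omega:=\{w>0\}$, where $w:=\phi-u$. We also refer to $w$ as the solution, and we set $\Lambda(w):=\{w=0\}$. A solution is *global* if $U=\mathbb C^n$, $\phi=|z|^2$, and $D^2w$ is bounded.

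Since $D^2w=0$ a.e. on $\Lambda$, every solution satisfies
$$\det(u_{j\bar k})=\chi_\Lambda\det(\phi_{j\bar k})\quad\text{a.e.} \tag{2.1}$$
We need three more standard results.

**2.3 Theorem (Weak Continuity; Bedford and Taylor [BeT]).** *If $C^{1,1}$ psh functions converge locally uniformly to a $C^{1,1}$ psh function, then the determinants of their complex Hessians converge weakly as measures.*

**2.4 Theorem (Bony's Principle [Bo]; see also [CIL, Lemma A.3]).** *If a $C^{1,1}$ function $v$ has a local maximum at $x$, and $\epsilon>0$, then $D^2v\le\epsilon I$ on a set of positive measure in each neighborhood of $x$.*

**2.5 Theorem (Hörmander's Estimate; taken from [H, Theorem 2.2.1′]).** *Let $\psi$ be the sum of a psh function and a smooth strictly psh function on $\mathbb C^n$. Let $\beta$ be a smooth, compactly supported, $\bar\partial$-closed $(0,1)$-form with $\int|\beta|^2e^{-\psi}<\infty$. Then $\bar\partial s=\beta$ has a solution with $\int|s|^2e^{-\psi}<\infty$.*

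## 3 Comparison Lemmas and Convergence in Measure

Let $u$ be a solution. For a.e. $z\in\Omega$ choose a unit vector $\sigma(z)$ with $\sum_ku_{j\bar k}\bar\sigma_k=0$ for all $j$, and define
$$Lv:=\sum v_{j\bar k}\,\sigma_j\bar\sigma_k .$$
Then $Lu=0$, $L|z|^2=1$, and $Lv\ge0$ a.e. for every psh $v\in C^{1,1}$.

Let $G\Subset U$ be open with $|G\cap\Lambda|=0$. We call $S\in C(\overline G)$ a *subsolution* in $G$ if it is a uniform limit of functions $S_k\in C(\overline G)\cap C^{1,1}_{loc}(G)$ with $LS_k\ge0$ a.e. Sums and uniform limits of subsolutions are subsolutions. The function $-u$ is a subsolution. So is every $u_e$, being the limit of $t^{-1}(u(z+te)-u(z))$ as $t\downarrow0$.

**3.1 Lemma (Maximum Principle).** *A subsolution in $G$ attains its maximum on $\partial G$.*

**Proof.** We have $L(S_k+\epsilon|z|^2)\ge\epsilon$ a.e., so by Theorem 2.4 the function $S_k+\epsilon|z|^2$ has no interior maximum. Let $\epsilon\downarrow0$ and $k\to\infty$. ∎

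The next lemma is the device used by Caffarelli [C2] to prove nondegeneracy and directional monotonicity.

**3.2 Lemma (Localization).** *Let $A>0$, and let $S$ be continuous on $\overline{B_R(x)}\subset U$. Suppose that $S\le0$ on $\Lambda$, that $S\le AR^2$, and that $S-A|z|^2$ is a subsolution in $\Omega\cap B_R(x)$. Then $S(x)\le0$.*

**Proof.** We may assume $x\in\Omega$. The subsolution $S-A|z-x|^2$ is nonpositive on the boundary of $\Omega\cap B_R(x)$, and hence at $x$. ∎

Now let $0$ be a free boundary point. After a linear change of coordinates, and after subtracting a pluriharmonic polynomial from $u$ and $\phi$, we may assume
$$\phi=|z|^2+O(|z|^3). \tag{3.1}$$
Set $w_r(z):=r^{-2}w(rz)$, and define $u_r$ and $\phi_r$ in the same way. Then $\phi_r\to|z|^2$ in $C^\infty_{loc}$.

**3.3 Lemma (Blowup Limits).** *Every sequence $r\downarrow0$ has a subsequence along which $w_r$ converges in $C^1_{loc}$ to a global solution $w_0$. Along it $\chi_{\Lambda(w_r)}\to\chi_{\Lambda(w_0)}$ in $L^1_{loc}$, and $0\in\partial\Lambda(w_0)$.*

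For linear uniformly elliptic operators the corresponding statement is in Blank and Teka [BlT, Section 5]. As there, we pass to weak limits on both sides of the equation.

**Proof.** The Hessians of the $w_r$ are uniformly bounded and $w_r(0)=|\nabla w_r(0)|=0$, so a subsequence converges. Put $u_0:=|z|^2-w_0$. By Equation (2.1) and Theorem 2.3, $\chi_{\Lambda(w_r)}$ converges weakly to $\det((u_0)_{j\bar k})$. It eventually vanishes on each compact subset of $\{w_0>0\}$. Hence $w_0$ is a global solution, and the weak limit is $\chi_{\Lambda(w_0)}$. Weak convergence of characteristic functions to a characteristic function implies convergence in $L^1_{loc}$.

Suppose that $w_0=0$ on some $B_{2R}$. Then Lemma 3.2, with $S=w_r$ and $A=1/2$, gives $w_r=0$ on $B_R$ for small $r$. This is impossible because $0$ is a free boundary point. ∎

## 4 Classification of Global Solutions

We call a global solution *cylindrical* if $\sum u_{j\bar k}e_j\bar e_k=0$ a.e. for some fixed $e\ne0$. By mollification, $u$ is then harmonic on every complex line parallel to $e$.

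**4.1 Lemma (A Barrier at Infinity).** *If a global solution $u$ is not cylindrical, then there are $k>0$ and an entire function $f\not\equiv0$ such that*
$$b:=k^{-1}\log|f|^2-u$$
*is nonpositive and tends to $-\infty$ as $|z|\to\infty$.*

**Proof.** Let $\tilde u$ be the convolution of $u$ with a Gaussian. Since $D^2u$ is bounded, so are $\tilde u-u$ and $D^2\tilde u$. The Gaussian is positive and $u$ is not cylindrical, so $\tilde u$ is strictly psh.

Take $\vartheta\in C_c^\infty(B_1)$ with $0\le\vartheta\le1$ and $\vartheta=1$ near $0$. Set $\psi:=k\tilde u+2n\vartheta\log|z|$, with $k$ so large that $\psi-\tilde u$ is psh. Solve $\bar\partial s=\bar\partial\vartheta$ by Theorem 2.5. Near $0$ the function $s$ is holomorphic and $e^{-\psi}$ is not integrable, so $s(0)=0$. Thus $f:=\vartheta-s$ is entire and $f(0)=1$. Since $\psi\le k\tilde u$, we also have $\int|f|^2e^{-k\tilde u}<\infty$.

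On $B_1(z)$ we can write $k\tilde u=2\operatorname{Re}\ell+O(1)$, uniformly in $z$, with $\ell$ complex affine. The mean value inequality for $|fe^{-\ell}|^2$ gives
$$|f(z)|^2e^{-k\tilde u(z)}\le C\int_{B_1(z)}|f|^2e^{-k\tilde u}\longrightarrow0\qquad\text{as }|z|\to\infty .$$
So $b\to-\infty$, and multiplying $f$ by a small constant makes $b\le0$. ∎

**4.2 Theorem (Convex or Cylindrical).** *Let $w$ be a global solution. If $|\Lambda|=0$, then it is cylindrical. If $|\Lambda|>0$, then $w$ is convex.*

**Proof.** Suppose that $|\Lambda|=0$ and that the solution is not cylindrical. For large $T$ the set $\{b>-T\}$ is bounded, open, and nonempty, and $Lb=0$ a.e. in it. This contradicts Lemma 3.1.

If $|\Lambda|>0$, then by Equation (2.1) the solution is not cylindrical, so $b$ is again available. As in [BeT] we use second differences. Fix $h\in\mathbb C^n$ and let
$$S:=2w-w(\cdot+h)-w(\cdot-h)=u(\cdot+h)+u(\cdot-h)-2u-2|h|^2 .$$
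Then $S$ is bounded, $S\le0$ on $\Lambda$, and $LS\ge0$. For $\tau>0$ the set $\{S+\tau b>0\}$ is a bounded open subset of $\Omega$, and its closure misses the zeros of $f$. Lemma 3.1 shows that it is empty. Letting $\tau\downarrow0$ gives $S\le0$ where $f\ne0$, and hence everywhere. ∎

For smooth solutions, $\partial u$ is holomorphic along the leaves of the Monge–Ampère foliation of Bedford and Kalka [BK]. We have no foliation, but the following consequence survives.

**4.3 Lemma (Functions of the Gradient).** *Let $u$ be a global solution, let $g:=\sum(a_jz_j+c_j\partial_ju)$ with $a_j,c_j\in\mathbb C$, and let $\Psi$ be continuous and subharmonic on $\mathbb C$. Then $\Psi(g)$ is a subsolution in every bounded open $G\subset\Omega$.*

**Proof.** By mollifying $\Psi$ we may assume that it is smooth. Take radial mollifiers $\eta$ and $\tilde\eta$ with $\eta+|\nabla\eta|\le C\tilde\eta$. Set $g_\delta:=g*\eta_\delta$ and $\tilde u_\delta:=u*\tilde\eta_\delta$.

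Fix $z\in G$ and freeze $\sigma=\sigma(z)$. Write $\partial_\sigma:=\sum\sigma_j\partial_j$ and $\bar\partial_\sigma:=\sum\bar\sigma_j\bar\partial_j$, and put
$$q(y):=\sum u_{j\bar k}(y)\sigma_j\bar\sigma_k\ge0,\qquad m:=(q*\tilde\eta_\delta)(z)=L(\tilde u_\delta-u)(z).$$
The Cauchy–Schwarz inequality for the form $(u_{j\bar k})$ gives $|\bar\partial_\sigma g|^2\le Cq$. Also $Lg_\delta=\sum c_j\,q*\partial_j\eta_\delta$. Therefore, at $z$,
$$|\partial_\sigma g_\delta|\le C,\qquad|\bar\partial_\sigma g_\delta|\le C\sqrt m,\qquad|Lg_\delta|\le Cm/\delta .$$
By the chain rule,
$$\begin{aligned}L\Psi(g_\delta)&=\Psi_{\zeta\bar\zeta}\big(|\partial_\sigma g_\delta|^2+|\bar\partial_\sigma g_\delta|^2\big)+2\operatorname{Re}\big(\Psi_{\zeta\zeta}\,\partial_\sigma g_\delta\,\bar\partial_\sigma g_\delta+\Psi_\zeta\,Lg_\delta\big)\\&\ge-C\sqrt m-Cm/\delta\ \ge\ -C'(\delta+m/\delta),\end{aligned}$$
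where $C'$ does not depend on $z\in G$ or on $\delta\le1$. Hence
$$\Psi(g_\delta)+C'\delta|z|^2+C'(\tilde u_\delta-u)/\delta$$
is a subsolution. It converges uniformly to $\Psi(g)$, because $|\tilde u_\delta-u|\le C\delta^2$. ∎

**4.4 Theorem (Conical Contact Sets).** *Let $w$ be a global solution whose contact set is a convex cone $K\subsetneq\mathbb C^n$ with nonempty interior. Then $K$ is admissible and $w=2\operatorname{dist}(\cdot,K)^2$.*

**Proof.** By Theorem 4.2, $w$ is convex. Choose $e$ with $\overline{B_2(-e)}\subset K$. If $|z|\le2R$, then $w(z-Re)=0$, so convexity gives
$$w\le Rw_e\quad\text{in }\overline{B_{2R}}. \tag{4.1}$$
Fix $\mu$ in the polar cone $N$, and define
$$g:=\sum(\bar\mu_jz_j+\mu_j\partial_ju)=2\,z\cdot\mu-\tfrac12w_\mu+\tfrac i2w_{i\mu}.$$
On $K$ we have $g=2z\cdot\mu\in(-\infty,0]$. Let $\Psi(\zeta):=\operatorname{Re}\sqrt\zeta$, using the principal branch. This function is continuous, subharmonic, and nonnegative, and it vanishes exactly on $(-\infty,0]$. Since $|g|\le C|z|$, we have $\Psi(g)\le C_1R^{1/2}$ in $B_{2R}$.

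Fix $x$, let $R>|x|$, and put
$$A:=C_1R^{-3/2},\qquad S:=\Psi(g)+A(w-Rw_e).$$
Then $S=0$ on $K$, and $S\le AR^2$ in $B_R(x)$ by Equation (4.1). Moreover,
$$S-A|z|^2=\Psi(g)-Au+AR\,u_e-2AR\,z\cdot e$$
is a subsolution by Lemma 4.3. Lemma 3.2 now yields
$$\Psi(g(x))\le AR\,w_e(x)=C_1R^{-1/2}w_e(x).$$
Letting $R\to\infty$, we find that $g$ takes values in $(-\infty,0]$ everywhere. In other words, for every $\mu\in N$,
$$w_{i\mu}\equiv0\qquad\text{and}\qquad\big(z-\tfrac14\nabla w(z)\big)\cdot\mu\le0 . \tag{4.2}$$

The first statement gives $\pm i\mu\in K$, which is Equation (1.2). The second gives $z-\frac14\nabla w\in K$, so $|\nabla w|\ge4d$, where $d:=\operatorname{dist}(\cdot,K)$.

Because $u$ is psh, $w_{\xi\xi}+w_{i\xi,i\xi}\le4|\xi|^2$. Together with convexity this gives $D^2w\le4I$. It follows that $w\le2d^2$, and that
$$0\le w\big(z-\tfrac14\nabla w\big)\le w-\tfrac18|\nabla w|^2 .$$
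Thus $2d^2\le\frac18|\nabla w|^2\le w\le2d^2$. ∎

## 5 The Shape of the Free Boundary

**5.1 Theorem (Uniqueness and Form of the Blowup Limit).** *Let $w$ be a solution satisfying Equation (3.1), with $0\in\partial\Lambda$. Suppose that $\Lambda$ has positive upper density at $0$. Then near $0$ the set $\Lambda$ is the image of a convex set with nonempty interior under a smooth diffeomorphism tangent to the identity. Its tangent cone $K$ at $0$ is admissible, and $w_r\to2\operatorname{dist}(\cdot,K)^2$ in $C^1_{loc}$ as $r\downarrow0$.*

**Proof.** By Lemma 3.3 some blowup limit $w_0$ has $|\Lambda(w_0)|>0$. By Theorem 4.2 it is convex, so $\Lambda(w_0)$ contains a ball $\overline{B_{4\delta}(-e_0)}$. Here $e_0\ne0$, since $0\in\partial\Lambda(w_0)$. As in Equation (4.1), we get $w_0\le(w_0)_e$ in $B_{3\delta}$ whenever $|e-e_0|\le\delta$.

For $0<|h|\le\delta$ write
$$\Delta_hv:=|h|^{-2}\big(v(\cdot+h)+v(\cdot-h)-2v\big).$$
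Fix $r$ in the blowup sequence so small that the following hold in $B_{3\delta}$ for all such $e$ and $h$:

1. $w_r-(w_r)_e\le\delta^2/2$.
2. The functions $\phi_r-(\phi_r)_e-\frac12|z|^2$ and $|z|^2-\Delta_h\phi_r$ are psh.

We drop the subscript $r$. By the second property, $w-w_e-\frac12|z|^2$ is a subsolution. Lemma 3.2, with $A=1/2$ and $R=\delta$, gives
$$w\le w_e\quad\text{in }B_{2\delta},\qquad\text{for all }|e-e_0|\le\delta. \tag{5.1}$$

Next let $M$ bound $D^2w$, put $A:=M/\delta^2$, and consider
$$S:=-\Delta_hw+2(A+1)(w-w_{e_0}).$$
Then $S\le0$ on $\Lambda$, and $S\le M$ in $B_{2\delta}$ by Equation (5.1). Also
$$S-A|z|^2=\Delta_hu+\big(|z|^2-\Delta_h\phi\big)+2(A+1)\big(w-w_{e_0}-\tfrac12|z|^2\big)$$
is a subsolution. Lemma 3.2 gives $S\le0$ in $B_\delta$. Letting $h\to0$, we obtain
$$D^2w\ge-C\,w_{e_0}I\quad\text{a.e. in }B_\delta. \tag{5.2}$$

Write $z=y+te_0$ with $y\cdot e_0=0$. By Equation (5.1), $w$ is monotone in an open cone of directions around $e_0$, and $w_{e_0}>0$ in $\Omega$. So in a small cylinder around $0$, and for small $\epsilon\ge0$,
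$$\{w\le\epsilon\}=\{t\le\gamma_\epsilon(y)\},$$
where the $\gamma_\epsilon$ are uniformly Lipschitz and decrease to $\gamma_0$. The map $(y,t)\mapsto(y,w)$ is a local $C^{1,1}$ diffeomorphism in $\Omega$. We may therefore differentiate the identity $w(y+\gamma_\epsilon e_0)=\epsilon$ twice at a.e. $(y,\epsilon)$. With $\tau:=\xi+(\gamma_\epsilon)_\xi e_0$, Equation (5.2) gives
$$(\gamma_\epsilon)_{\xi\xi}=-\frac{w_{\tau\tau}}{w_{e_0}}\le2C_2|\xi|^2,$$
with $C_2$ independent of $\epsilon$. Hence $\gamma_0-C_2|y|^2$ is concave, which proves the first assertion.

It follows that $r^{-1}\Lambda$ converges to a closed convex cone $K\subsetneq\mathbb C^n$ with nonempty interior, locally in measure and in Hausdorff distance. Let $w_1$ be any blowup limit. By Lemma 3.3, $\Lambda(w_1)$ agrees with $K$ up to a null set. By Theorem 4.2 it is convex, so it equals $K$. Theorem 4.4 finishes the proof. ∎

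The next two constructions use the elementary fact that
$$\operatorname{dist}(\nu,K)=|\nu|\quad\text{if and only if}\quad\nu\in N. \tag{5.3}$$
Both take place in a ball $B\subset\mathbb C^n$ carrying an obstacle $\phi$ and a psh function $\rho\le\phi$. Lemma 7.1 places these data in $X$, up to a positive factor $c$. We divide all local potentials by $c$, which changes neither $\Lambda$ nor its cones. The local potential $u$ of the envelope then has the following property:
$$\text{If $v\le\phi$ is psh in $B$ and $v=\rho$ near $\partial B$, then $v\le u$.} \tag{5.4}$$

**5.2 Theorem (Every Admissible Cone Occurs).** *Given $(X,\omega)$ and an admissible cone $K$, there is an $F\in C^\infty(X)$ whose contact set has tangent cone $K$ at some nondegenerate point.*

**Proof.** We may assume that $N\subset\mathbb R^n$ and $K=K'+i\mathbb R^n$. Let $Y$ be the set of unit vectors in $N$. For $Z\in\mathbb C^n$ put $\xi_j:=\log|Z_j|$, and define
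$$\ell_0:=\sum(\xi_j+2),\qquad\rho:=\sum\big[(\xi_j+2)_++(\xi_j-2)_+\big].$$
Then $\rho$ is continuous and psh, and $\rho-\ell_0=\sum(|\xi_j|-2)_+$. Choose a smooth $\phi\ge\rho$ which equals $\rho$ exactly where $\xi\in\{0\}\cup Y$, and which equals $\ell_0+2|\xi|^2$ for $\xi$ near $0$. Apply Lemma 7.1 on a ball containing the closed polydisc $\{\max\xi_j\le3\}$. Near $Z=(1,\dots,1)$ we use the coordinates $z_j=\log Z_j$, in which $\phi_{j\bar k}=\delta_{jk}$.

By Equation (5.4), $\rho\le u\le\phi$. For $\nu\in Y$, pull $u-\ell_0$ back to the strip $0\le\operatorname{Re}\zeta\le1$ by the map $Z_j=\exp(\zeta\nu_j)$. The result is bounded, subharmonic, nonnegative, and zero on both edges, so it vanishes. Therefore
$$w(t\nu)=2t^2\qquad\text{for }\nu\in Y\text{ and small }t\ge0. \tag{5.5}$$

Now let $x$ range over a compact subset of the interior of $K'$, and set $\ell:=4t\,x\cdot\xi-2t^2|x|^2$. For small $t>0$ we claim that $\ell_0+\ell\le\phi$ on the set $\{\max|\xi_j|\le3\}$. Near $\xi=0$ this holds by convexity. Near $Y$ it holds because $\ell<0$. On the rest of the set it holds because $\phi-\ell_0$ has a positive lower bound.

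On the boundary of this set $\ell_0+\ell<\rho$. So $\max(\rho,\ell_0+\ell)$, extended by $\rho$, can be used in Equation (5.4). It touches $\phi$ where $\xi=tx$, and hence $tx+iy\in\Lambda$ for all small $y\in\mathbb R^n$.

Thus $0$ is a free boundary point of positive density, and its tangent cone contains $K$. By Theorem 5.1 and Equations (5.3) and (5.5), the polar of the tangent cone contains $N$. The tangent cone is therefore $K$. ∎

## 6 A Counter-Example to Generic Regularity

Let $n\ge2$, write $z=(z_1,z_2,z'')$, and set $B:=B_3$. Our model obstacle is
$$\phi_0:=(|z_1|^2-1)^2+(|z_2|^2-1)^2+|z''|^2+4|z_1-1|^2|z_2-1|^2 .$$
It vanishes exactly on the boundary circles $\Gamma_1$ and $\Gamma_2$ of the discs
$$f_1^0(\zeta):=(\zeta,1,0),\qquad f_2^0(\zeta):=(1,\zeta,0),\qquad\zeta\in\overline{\mathbb D}.$$
These circles meet at $p:=(1,1,0)$, where the complex Hessian of $\phi_0$ is $\operatorname{diag}(2,2,1,\dots,1)$. We also define
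$$\rho:=\tfrac14\exp(|z|^2/18)\Big[(|z_1|^2-1)_+^2+(|z_2|^2-1)_+^2+|z''|^2\Big].$$
Then $\rho\in C^{1,1}$, and $\rho\le\phi_0/2$ on $\overline B$.

Let $\eta:=|z|^2/18$, and let $s$ be $(|z_j|^2-1)_+$ or $|z''|$. Completing a square shows that the Levi form of $e^\eta s^2$ in a unit direction $\sigma$ is at least $e^\eta s^2(\frac1{18}-|\partial_\sigma\eta|^2)$. So $\rho$ is psh in $B_4$. With $Q:=\overline{\mathbb D}^2\times\{0\}$, it satisfies
$$(\rho_{j\bar k})\ge\tfrac1{36}\,\rho\,I\ge\tfrac1{144}\operatorname{dist}(z,Q)^2I\quad\text{a.e. in }B. \tag{6.1}$$

In this section $\phi$ is a smooth real function close to $\phi_0$ in $C^{12}(\overline B)$. The symbol $o(1)$ denotes a quantity which tends to zero as $\phi\to\phi_0$ in that norm.

We first perturb the two discs. The method of discs attached to the graph of $\partial\phi$ comes from Lempert [L], Semmes [Se], and Donaldson [Do]. The additional point here is that the boundaries can be made to cross, with isotropic tangents.

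**6.1 Lemma (Two Crossing Discs).** *For $\phi$ close to $\phi_0$ there are holomorphic discs $f_j=f_j^0+o(1)$ in $C^{8,1/2}(\overline{\mathbb D})$, $j=1,2$, such that:*

1. *The functions $(\partial_l\phi)\circ f_j$ on $\partial\mathbb D$ extend holomorphically to $\mathbb D$.*
2. *$f_1(1)=f_2(1)=:a$.*
3. *$I:=\operatorname{Im}\sum\phi_{l\bar m}(f_1(1))\,f_{1,l}'(1)\,\overline{f_{2,m}'(1)}=0$.*

**Proof.** Let $\Pi$ be the projection of $C^{8,1/2}(\partial\mathbb D,\mathbb C^n)$ onto the subspace $\mathcal N$ of functions with only negative Fourier modes. It is bounded, by Privalov's theorem. Let $e_j$ be the standard basis vectors, and let $\mathcal N_j$ be the quotient of $\mathcal N$ by the real line $i\mathbb R\,\zeta^{-1}e_j$. Consider the $C^1$ map of real Banach spaces
$$\mathcal G(\phi,f_1,f_2):=\big(\Pi(\partial\phi\circ f_1),\ \Pi(\partial\phi\circ f_2),\ f_1(1)-f_2(1),\ I\big)\in\mathcal N_1\times\mathcal N_2\times\mathbb C^n\times\mathbb R .$$
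It vanishes at $(\phi_0,f_1^0,f_2^0)$.

*Claim: At this point the derivative in $(f_1,f_2)$ is onto and has finite dimensional kernel.*

On the circle $2+4|\zeta-1|^2=2|2-\zeta|^2$. Hence a holomorphic variation $\xi$ of $f_1^0$ changes $\partial\phi_0\circ f_1$, to first order, by
$$\Big(2\bar\xi_1+2\zeta^{-2}\xi_1,\quad2\xi_2+2|2-\zeta|^2\bar\xi_2,\quad\overline{\xi''}\Big).$$
If $\xi_1=\sum c_m\zeta^m$, then the projection of the first entry is
$$2(c_1+\bar c_1)\zeta^{-1}+2(c_0+\bar c_2)\zeta^{-2}+2\sum_{m\ge3}\bar c_m\zeta^{-m}.$$
This takes every value modulo $i\mathbb R\zeta^{-1}$, and its kernel is finite dimensional. The projection of the second entry equals a given $\beta$ exactly when
$$\overline{(2-\zeta)\xi_2}=\Pi\big(\beta/(4-2\zeta)\big)+\text{constant}.$$
The projection of the third entry is onto, with the constants as its kernel. The same holds for $f_2^0$ with the first two coordinates exchanged.

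So the derivative of the first two components of $\mathcal G$ is onto. Its kernel is finite dimensional, and it contains the pairs
$$\xi=\Big(it_1\zeta,\ \frac{a_1}{2-\zeta},\ b_1\Big),\qquad\tilde\xi=\Big(\frac{a_2}{2-\zeta},\ it_2\zeta,\ b_2\Big),$$
with $t_j\in\mathbb R$, $a_j\in\mathbb C$, and $b_j\in\mathbb C^{n-2}$. On these pairs the derivative of the third component is
$$(it_1-a_2,\ a_1-it_2,\ b_1-b_2),$$
which takes every value in $\mathbb C^n$.

Finally, the pair $\xi=(0,i/(2-\zeta),0)$, $\tilde\xi=(0,i\zeta,0)$ lies in the kernel of the first three components. The function $(\phi_0)_{1\bar2}=4(\bar z_1-1)(z_2-1)$ vanishes to second order at $p$. So the derivative of $I$ along this pair is
$$\operatorname{Im}\big((\phi_0)_{2\bar2}(p)\,\xi_2'(1)\big)=\operatorname{Im}(2i)=2\ne0 .$$
This proves the claim.

The implicit function theorem now gives discs $f_j=f_j^0+o(1)$ with $\mathcal G=0$. They satisfy properties 2 and 3. Moreover $\partial\phi\circ f_j-i\lambda_j\zeta^{-1}e_j$ extends holomorphically for some $\lambda_j\in\mathbb R$. But
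$$0=\oint d(\phi\circ f_j)=2\operatorname{Re}\oint\sum_l\partial_l\phi(f_j)\,df_{j,l}=-4\pi\lambda_j\operatorname{Re}f_{j,j}'(0),$$
and $f_{j,j}'(0)$ is close to $1$. Hence $\lambda_j=0$, which is property 1. ∎

Next we build a psh function below $\phi$ which is harmonic on both discs.

**6.2 Lemma (A Common Minorant).** *For $\phi$ close to $\phi_0$ there are a diffeomorphism $\Phi=\mathrm{id}+o(1)$ of $B$ and a real function $H=o(1)$, both in $C^7$, with the following properties:*

1. *$\Phi\circ f_j^0=f_j$. Outside $B_2$ we have $\Phi=\mathrm{id}$ and $H=0$.*
2. *$\Phi$ is holomorphic and $H$ is pluriharmonic on $\mathbb D^2\times\{|z''|<1/2\}$.*
3. *$\phi\circ\Phi-H=(1+o(1))\,\phi_0$ uniformly in $B$.*
4. *The function $v:=(H+\rho)\circ\Phi^{-1}$ is psh, and $v\le\phi$.*

**Proof.** We extend functions on $\overline{\mathbb D}$ to $\mathbb C$ by a linear extension operator which is bounded in $C^7$ and $C^8$. Fix $\vartheta\in C_c^\infty(B_2)$ equal to $1$ near $\overline{\mathbb D}^2\times\{|z''|\le1/2\}$. Define
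$$\Phi(z):=z+\vartheta(z)\big[(f_1-f_1^0)(z_1)+(f_2-f_2^0)(z_2)-(a-p)\big].$$
This map is $C^8$ close to the identity, and it has the properties required of it in 1 and 2.

Put $\tilde\phi:=\phi\circ\Phi$. By the chain rule and Lemma 6.1, the function $(\partial_l\tilde\phi)\circ f_j^0$ on $\partial\mathbb D$ has a holomorphic extension $\alpha_{jl}$. Since $\nabla\phi_0=0$ on $\Gamma_j$, we have $\alpha_{jl}=o(1)$ in $C^7(\overline{\mathbb D})$. Differentiating along the two circles at $p$ gives
$$\alpha_{12}'(1)=\partial_1\partial_2\tilde\phi(p)-\tilde\phi_{2\bar1}(p),\qquad\alpha_{21}'(1)=\partial_1\partial_2\tilde\phi(p)-\tilde\phi_{1\bar2}(p).$$
The condition $I=0$ says exactly that $\tilde\phi_{1\bar2}(p)$ is real. So these two numbers have a common value $\beta$. Define
$$\begin{aligned}g(z):={}&\tfrac12\tilde\phi(p)+\sum_{j=1}^2\Big[\int_1^{z_j}\alpha_{jj}+\sum_{l\ne j}\alpha_{jl}(z_j)(z_l-p_l)\Big]\\&-\sum_l\partial_l\tilde\phi(p)(z_l-p_l)-\beta(z_1-1)(z_2-1).\end{aligned}$$
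Using $\alpha_{jl}(1)=\partial_l\tilde\phi(p)$ and the definition of $\beta$, direct differentiation gives $(\partial_lg)\circ f_j^0=\alpha_{jl}$ for all $j$ and $l$. Extend the functions of one variable in this formula, and set $H:=2\vartheta\operatorname{Re}g$. Properties 1 and 2 now hold.

The function $E:=\tilde\phi-H-\phi_0$ is $o(1)$ in $C^4$. Its gradient vanishes on the connected set $\Gamma_1\cup\Gamma_2$, and $E(p)=0$, so $E$ also vanishes there. Lemma 7.2 gives property 3. In particular $\tilde\phi-H\ge\phi_0/2\ge\rho$, so $v\le\phi$.

It remains to show that $v$ is psh. Let $\Theta:=\Phi^{-1}$ and $d:=\operatorname{dist}(z,Q)$. By property 2 and continuity, $H_{j\bar k}$ vanishes on $Q$ together with its derivatives up to order five. Likewise $\bar\partial\Theta$ vanishes on $\Phi(Q)$ together with its derivatives up to order five. Taylor's formula gives
$$|H_{j\bar k}(z)|+|\bar\partial\Theta(\Phi(z))|+|\nabla\bar\partial\Theta(\Phi(z))|\le o(1)\,d^2 .$$
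The function $H+\rho$ is bounded in $C^{1,1}$. Hence, for a.e. $z$,
$$v_{j\bar k}(\Phi(z))=\sum\rho_{l\bar m}(z)\,\partial_j\Theta_l\,\overline{\partial_k\Theta_m}+o(1)\,d^2 .$$
By Equation (6.1) this matrix is nonnegative when $\phi$ is close enough to $\phi_0$. Since $v\in C^{1,1}$, it is psh. ∎

**6.3 Theorem (Stable Corner).** *Let $F_0\in C^\infty(X)$ be obtained from $(\phi_0,\rho)$ by Lemma 7.1. For every smooth $F$ sufficiently close to $F_0$ in $C^{12}$, the contact set has a nondegenerate corner. Its tangent cone is the intersection of two half-spaces, with opening angle $\pi/2+o(1)$.*

**Proof.** In $B$ the obstacle $F$ is represented by a function $\phi$ close to $\phi_0$. By Lemma 7.1, Equation (5.4) still holds. With $v$ from Lemma 6.2 we get
$$v\le u\le\phi\quad\text{in }B. \tag{6.2}$$
The function $v\circ f_j=H\circ f_j^0$ is harmonic, and it equals $\phi\circ f_j$ on $\partial\mathbb D$. The maximum principle therefore gives $u\circ f_j=v\circ f_j$. Consequently
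$$w\circ f_j=(\tilde\phi-H)\circ f_j^0. \tag{6.3}$$
By property 3 of Lemma 6.2 this is positive in $\mathbb D$ and zero on $\partial\mathbb D$. So $a=f_j(1)$ is a free boundary point. It is nondegenerate because it is close to $p$.

We identify the tangent space at $a$ with $\mathbb C^n$ by the complex linear map $d\Phi(p)$. The metric at $a$ becomes $\|z\|^2:=\sum\tilde\phi_{j\bar k}(p)z_j\bar z_k$, and we use it for distances and polar cones. The blowup limits of $w$ at $a$ become the limits $W$ of $r^{-2}w(\Phi(p+rz))$.

Let $q$ be the quadratic Taylor polynomial of $\tilde\phi-H$ at $p$. Then $q-\|z\|^2$ is pluriharmonic. By Equation (6.2) we have $u\circ\Phi-H\ge\rho$. Passing to the limit gives
$$V:=q-W\ge c_0\big[(\operatorname{Re}z_1)_+^2+(\operatorname{Re}z_2)_+^2+|z''|^2\big],\qquad V(0)=0, \tag{6.4}$$
with $c_0>0$.

Suppose that $W$ were cylindrical in a direction $e$. Then $V$ would be harmonic and nonnegative on $\mathbb Ce$, and so it would vanish there. Equation (6.4) then forces $e=0$. Thus $|\Lambda(W)|>0$ by Theorem 4.2, and $\Lambda$ has positive upper density at $a$ by Lemma 3.3. Theorem 5.1 now gives $W=2\operatorname{dist}(\cdot,K)^2$ for an admissible cone $K$. We determine its polar cone $N$.

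Since $\tilde\phi-H$ vanishes on $\Gamma_j$, we have $q(ie_j)=0$ for $j=1,2$. Since $q(e_j)+q(ie_j)=2\|e_j\|^2$, Equation (6.3) gives
$$W(-e_j)=q(e_j)=2\|e_j\|^2 .$$
By Equation (5.3), both $-e_1$ and $-e_2$ belong to $N$.

Conversely, let $\nu\in N$. Then $\pm i\nu\in K$, so $W(\zeta\nu)=2(\operatorname{Re}\zeta)^2\|\nu\|^2$ for $\operatorname{Re}\zeta\ge0$. On this half-plane $V(\zeta\nu)$ is therefore a harmonic quadratic form. It is nonnegative, so it is zero. Equation (6.4) now shows that $\nu''=0$, and that $\nu_1$ and $\nu_2$ are real and nonpositive.

Hence $N$ is generated by $-e_1$ and $-e_2$. The angle between these vectors is $\pi/2+o(1)$, because $(\tilde\phi_{j\bar k}(p))$ tends to a diagonal matrix. ∎

By Theorem 5.1, near $a$ the set $\Lambda$ is the closure of its interior, and $\theta>0$ there. So the corner is also a corner of the support of the equilibrium measure.

## 7 Appendix

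**7.1 Lemma (Placing a Local Model in $X$).** *Let $B=B_R$. Near $\overline B$, let $\rho\ge0$ be continuous and psh, and let $\phi$ be smooth. Suppose that $\phi\ge\rho$ on $\overline B$ and $\phi>\rho$ on $\partial B$. Then there are a chart identifying a neighborhood of $\overline B$ with an open subset of $X$, a potential $\varphi$ for $\omega$, a constant $c>0$, and $F_0\in C^\infty(X)$ with $\varphi+F_0=c\phi$ on $B$.*

*Moreover, the following holds for every smooth $F$ uniformly close to $F_0$. If $v$ is psh in $B$, $v=\rho$ near $\partial B$, and $cv\le\varphi+F$, then $cv\le\varphi+P(F)$.*

**Proof.** By taking its maximum with $C(|z|-R')$, for $R'$ slightly larger than $R$ and $C$ large, we extend $\rho$ to a nonnegative continuous psh function on $\mathbb C^n$.

Take a chart $\{|Z|<2\}$ in $X$ with a potential $\varphi>1$. Let $\vartheta$ be a cutoff supported in $\{|Z|<1\}$ and equal to $1$ near $0$. For small $\epsilon>0$ the function $\lambda:=\epsilon\vartheta\log|Z|$ is $\omega$-psh on $X$. Choose $r<1/(2R)$ so that $\varphi+\lambda<0$ for $|Z|\le2rR$. Then choose $c>0$ so that $c\rho(Z/r)\le1$ for $|Z|\le1$. Define
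$$v_0:=\max\big(\lambda,\ c\rho(Z/r)-\varphi\big)\quad\text{for }|Z|<1,$$
and $v_0:=0$ elsewhere. This function is continuous and $\omega$-psh. In the coordinates $z=Z/r$ it satisfies $\varphi+v_0=c\rho$ near $\overline B$.

Patch $c\phi-\varphi$ with a large constant just outside $\overline B$. This gives a smooth $F_0$ with $F_0>v_0$ on the compact set $X\setminus B$, and the same inequality holds for $F$ close to $F_0$. Given $v$, the function equal to $cv-\varphi$ in $B$ and to $v_0$ elsewhere is $\omega$-psh and lies below $F$. It therefore lies below $P(F)$. ∎

**7.2 Lemma (Division by the Model).** *In the notation of Section 6, suppose that $E\in C^4(\overline B)$ vanishes on $\Gamma_1\cup\Gamma_2$ together with its gradient. Then $|E|\le C\|E\|_{C^4}\,\phi_0$.*

**Proof.** Normalize $\|E\|_{C^4}=1$. Away from the torus $\{|z_1|=|z_2|=1,\ z''=0\}$ the function $\phi_0$ has a positive lower bound. Near the torus write $z_j=(1+x_j)e^{iy_j}$ with $|y_j|\le\pi$, and let $x:=(x_1,x_2,z'')$. Then
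$$\phi_0\ge c\,(|x|^2+y_1^2y_2^2),\qquad E=E_0(y)+x\cdot E_1(y)+O(|x|^2).$$
The function $E_1$ vanishes on both coordinate axes, so integrating $\partial_{y_1}\partial_{y_2}E_1$ gives $|E_1|\le C|y_1y_2|$. Both $E_0$ and $\nabla E_0$ vanish on the axes, so integrating $\partial_{y_1}^2\partial_{y_2}^2E_0$ gives $|E_0|\le Cy_1^2y_2^2$. Hence $|E|\le C(|x|^2+y_1^2y_2^2)$. ∎
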